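\documentclass[11pt]{amsart}

\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[square]{natbib}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}

\allowdisplaybreaks

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Err}{\mathcal E}
\newcommand{\defn}[1]{\textbf{#1}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}

\title{The bubble diagram of the critical XY model in 3D is infinite}
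\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Place a unit vector of the plane at each site of $\Z^3$ and couple
neighbors ferromagnetically. At the critical point, correlations are
expected to decay like $\abs x^{-1-\eta}$, and the Simon--Lieb inequality
of 1980 gives $\eta\leq1$. We prove that the critical two-point function
is not square summable. Hence $\eta\leq1/2$ if this exponent exists.
Duminil-Copin and Panis obtained these conclusions for the Ising model by
reflecting random currents. Our proof is based on a variational lower
bound for the two-point function.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The \defn{XY model} assigns an angle to every site of a lattice and favors
configurations in which neighboring angles are close. On $\Z^3$ it is the
standard lattice model of the superfluid transition. Its \defn{bubble
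diagram} is the sum of the squared correlations between one spin and all
the others. Finiteness of this sum at the critical point is the usual
criterion for mean-field behavior.

The criterion is expected to fail in three dimensions. Numerical work
indicates that critical correlations decay with exponent about $1.038$
\citep{CHPRV01}, whereas square summability requires an exponent of at
least $3/2$. The classical inequalities allow every exponent between $1$
and $2$, so they leave the question open.

\subsection{Main results}\label{ssec:main-results}

For a finite set $\Lambda\subset\Z^3$ and $\beta>0$, give
$\theta\in(\R/2\pi\Z)^\Lambda$ the density
\begin{equation}\label{eq:model}
\frac1Z\exp\Bigl(\beta\sum_{xy}\cos(\theta_x-\theta_y)\Bigr)
\end{equation}
with respect to normalized Haar measure, where the sum is over the
nearest-neighbor edges of $\Lambda$. Let $\av\cdot_\beta$ be the limiting
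expectation as $\Lambda\uparrow\Z^3$. The two-point function, the
susceptibility, and the critical point are
\[
G_\beta(x)\coloneqq\av{\cos(\theta_0-\theta_x)}_\beta,\qquad
\chi(\beta)\coloneqq\sum_xG_\beta(x),\qquad
\beta_c\coloneqq\sup\{\beta:\chi(\beta)<\infty\}\, .
\]
It is known that $0<\beta_c<\infty$ and that $G_\beta$ decays exponentially
for $\beta<\beta_c$ \citep{FSS76,Sim80,Lie80,Riv80}.

\begin{theorem}\label{thm:main}
For the XY model on $\Z^3$,
\[
\sum_{x\in\Z^3}G_{\beta_c}(x)^2=\infty\, .
\]
\end{theorem}

Correlations are largest along the coordinate axes, so the theorem has the
following consequence. Here $e_1$ is the first basis vector.

\begin{corollary}\label{cor:eta}
For every $\varepsilon>0$ there are infinitely many $n$ with
\[
G_{\beta_c}(ne_1)\geq n^{-3/2}(\log n)^{-1/2-\varepsilon}\, .
\]
In particular, if $G_{\beta_c}(x)=\abs x^{-1-\eta+o(1)}$ as
$\abs x\to\infty$, then $\eta\leq1/2$.
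\end{corollary}

Since $G_\beta$ increases with $\beta$, Theorem~\ref{thm:main} also holds if
the critical point is defined by the onset of long-range order. The proof
is by contradiction and gives no rate of divergence.

\subsection{Notation and conventions}\label{ssec:notation}

\begin{itemize}
\item We usually omit $\beta$ from the notation. A subscript $*$ means
that $\beta=\beta_c$. Unless another limit is indicated, $o(\cdot)$ refers
to $\beta\uparrow\beta_c$.
\item $\abs x$ is the supremum norm of $x\in\Z^3$, and $\abs x_1$ is its
$\ell^1$ norm. For functions on $\Z^3$, $\norm f_p$ is the $\ell^p$ norm,
$f*g$ is the convolution, and $f_+=\max\{f,0\}$. The indicator of $\{x\}$
is $\delta_x$, and $D$ is the indicator of the six neighbors of the origin.
\item The letters $c$ and $C$ stand for positive constants whose values
can differ between occurrences. They are uniform for $\beta$ in a left
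neighborhood of $\beta_c$.
\end{itemize}

\subsection{Proof overview}\label{ssec:proof-overview}

Suppose that
\begin{equation}\label{eq:bubble}
\norm{G_*}_2<\infty\, .\tag{B}
\end{equation}
By Cauchy--Schwarz, a box carrying half of the mass of $G$ must then have
side at least $c\chi^{2/3}$. On the other hand, $G$ is a sum over
self-interacting walks whose typical length is of order $\chi$. We show
that under \eqref{eq:bubble} these walks forget their past. They therefore
spread diffusively, and cannot travel as far as $\chi^{2/3}$.

The assumption \eqref{eq:bubble} makes the interaction with the distant
past negligible. The interaction with the recent past remains of order one,
because the model has no small parameter. Most of the work goes into
showing that the recent past changes the total weight of the continuations
of a walk but not the distribution of their endpoint.

\medskip
\noindent\textbf{Step 1: A variational bound.}
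The past of a walk acts on its future by shortening the spins it has
visited. Write $G^t(y,x)$ for the two-point function in which the spin at
$u$ has length $\sqrt{1-t_u}$. Every finitely supported $\omega\geq0$ gives
a lower bound (Lemma~\ref{lem:variational}),
\begin{equation}\label{eq:overview-bound}
G^t\geq2\,G^t\omega G^t-2\,G^t\omega G^t\omega G^t\, .
\end{equation}
The products are matrix products, $\omega$ acts as a diagonal matrix, and
the inequality is entrywise.

\medskip
\noindent\textbf{Step 2: A test function on many scales.}
We spread $\omega$ over a large number of well separated scales. For fixed
$t$ and $y$, this shows that $G^t(y,\cdot)\geq\psi G$ up to an error
$o(\chi)$ in $\ell^1$, where $\psi=\psi(t,y)$ is defined at the critical
point (Lemma~\ref{lem:lower}). The constants $\psi$ are large enough to
account for all of the mass of $G$, so the inequality is an approximate
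equality on average. Together with \eqref{eq:bubble}, this gives loss of
memory (Proposition~\ref{prop:memory}).

\medskip
\noindent\textbf{Step 3: A renewal equation at each frequency.}
Loss of memory yields an approximate renewal equation for $G$. Let $\xi_2$
be the standard deviation of $x_1$ under $G/\chi$, and let $\beta'$ be $m$
times as far from $\beta_c$ as $\beta$ is. We deduce in
Proposition~\ref{prop:frequency} that
\[
\frac1\chi\sum_xG(x)(1-\cos kx_1)\leq Cmk^2\xi_2(\beta')^2+o(1)\, .
\]
Thus dividing $\beta_c-\beta$ by $m$ multiplies the length scale by at most
$C\sqrt m$. Since $\chi$ has order $(\beta_c-\beta)^{-1}$
(Proposition~\ref{prop:chi}) and $1/2<2/3$, we reach a contradiction along
a suitable sequence of temperatures.

\subsection{Related results}\label{ssec:related-work}

\subsubsection{Bounds on critical two-point functions}
The infrared bound of \citet{FSS76} and the inequality of \citet{Sim80},
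\citet{Lie80}, and \citet{Riv80}, combined with the monotonicity of
\citet{MMS77}, give
\[
c\abs x^{-2}\leq G_{\beta_c}(x)\leq C\abs x^{-1}\qquad(x\neq0)\, .
\]
To our knowledge, the resulting bound $\eta\leq1$ had not been improved for
the XY model on $\Z^3$.

The closest earlier work is that of \citet{DCP24}. For the Ising and
one-component $\varphi^4$ models, they proved that the critical bubble
diverges in dimensions three and four, and that $\eta\leq1/2$ in dimension
three if $\eta$ exists. Their argument applies the switching principle to a
random current folded across a hyperplane. We do not know how to carry it
over to two-component spins. Their result is quantitative and includes
dimension four, which ours does not.

\subsubsection{The bubble condition}
For the Ising model, a finite bubble implies that $\chi$ has order
$(\beta_c-\beta)^{-1}$ \citep{Aiz82,AG83}; see \citet{Fro82} for diagram
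bounds for spins with one or two components. In
Section~\ref{sec:susceptibility} we make a convergent diagram small by
pulling its two ends apart, as \citet{AN84} did for percolation.
\citet{DMPS26} prove mean-field bounds for the spread-out XY model above
four dimensions by comparing two-point functions at different temperatures
with random walks. Their method requires the diagram to be small.

\subsubsection{Walk expansions and mixing}
We use the walk expansion of \citet{BFS82}. The estimates in
Section~\ref{sec:walks} are standard consequences of this expansion
\citep{Fro82,BFS83}, and we prove them in the form that we need.

Lemma~\ref{lem:variational} comes from the duplicate variables of
\citet{Gin70}. A similar use of Cauchy--Schwarz after passing to sums and
differences appears in the work of \citet{RSD17} on lattice Gaussians. The
idea of averaging a second-moment bound over many scales is taken from the
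mixing theorem for Ising random currents of \citet[Theorem~6.4]{ADC21},
which \citet{Pan24} used to construct an incipient infinite cluster.

\section{Correlation inequalities and walks}\label{sec:walks}

The results of this section and the next do not use \eqref{eq:bubble}.

\subsection{Duplicate variables}\label{ssec:duplicate}

In \eqref{eq:model}, allow an arbitrary coupling $J_e\geq0$ on each edge
$e$. For $P\in\Z^\Lambda$ and a family $\mathbf n=(n_e)$ of nonnegative
integers, set
\[
N_{\mathbf n}(P)\coloneqq\prod_e\Bigl(\frac{(2J_e)^{n_e}}{n_e!}\Bigr)^{1/2}
\int\cos(P\cdot\alpha)\prod_{e=xy}\cos^{n_e}(\alpha_x-\alpha_y)\dd\alpha\, .
\]
We regard $N(P)$ as a vector indexed by $\mathbf n$.

\begin{lemma}[Ginibre]\label{lem:gram}
For $A,B\in\Z^\Lambda$,
\begin{align}
Z^2\av{\cos(A\cdot\theta)}\av{\cos(B\cdot\theta)}
&=N(A+B)\cdot N(A-B),\label{eq:gram}\\
2Z^2\Cov\bigl(\cos(A\cdot\theta),\cos(B\cdot\theta)\bigr)
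&=\norm{N(A+B)-N(A-B)}_2^2\, .\label{eq:cov}
\end{align}
The right side of \eqref{eq:cov} is nondecreasing in every coupling.
\end{lemma}

\begin{proof}
Write the left side of \eqref{eq:gram} as the integral of
$e^{iA\cdot\theta+iB\cdot\theta'}$ against two copies of the weight. The
map $(\alpha,\alpha')\mapsto(\alpha+\alpha',\alpha-\alpha')$ is a
surjective homomorphism of the torus, so it preserves Haar measure. It
turns the weight of an edge $e=xy$ into
$\exp(2J_e\cos(\alpha_x-\alpha_y)\cos(\alpha'_x-\alpha'_y))$. Expanding
the exponentials gives \eqref{eq:gram}. In particular,
$Z^2\av{\cos(P\cdot\theta)}=\norm{N(P)}_2^2$, and \eqref{eq:cov} follows
from the product formula for cosines. Each term in the squared norm is a
nonnegative constant times a monomial in the couplings.
\end{proof}

Thus $\av{\cos(A\cdot\theta)}$ is nonnegative and nondecreasing in the
couplings. It follows that the infinite-volume state exists, has the
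symmetries of $\Z^3$, and is left-continuous in $\beta$.

We also use the inequalities of \citet{MMS77}: the function $G(x)$ is
nonincreasing in each $\abs{x_i}$, and
\begin{equation}\label{eq:mms}
G(x)\leq G(y)\qquad\text{whenever }\abs y_1\leq\abs x\, .
\end{equation}
Summing over $y$ gives $G(x)\leq\min\{1,C\chi\abs x^{-3}\}$. Hence, for
$\beta<\beta_c$,
\begin{equation}\label{eq:shift}
\sum_{x:\,x_1=0}G(x)\leq C\chi^{2/3},\qquad
\norm{G(\cdot-u)-G}_1\leq C\abs u\chi^{2/3}\, .
\end{equation}
The second bound follows from the first by telescoping along lines when
$u$ is a unit vector, and then by the triangle inequality.

\subsection{Shortened spins}\label{ssec:shortened}

Let $t\colon\Z^3\to[0,\infty)$ have finite support. Call $t$
\defn{admissible} if $t\leq1$. In that case put $r_x=\sqrt{1-t_x}$, and
write $\av\cdot^t$ and $Z^t$ for the expectation and partition function
with couplings $\beta r_xr_y$. Inside $\av\cdot^t$, the symbol $\phi_x$
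means $r_xe^{i\theta_x}$. Define
\[
G^t(x,y)\coloneqq\av{\phi_x\overline\phi_y}^t,\qquad
z(t)\coloneqq Z^t/Z\, .
\]
If $t$ is not admissible, set $z(t)=0$. For admissible $t$, the ratio
$z(t)$ is the expectation of a positive continuous local function, so it
has a positive infinite-volume limit. By Lemma~\ref{lem:gram}, both $z(t)$
and $G^t$ are nonincreasing in $t$. In finite and infinite volume,
$0\leq G^t(x,y)\leq G(y-x)$.

\begin{lemma}\label{lem:z}
The ratio $z(t)$ is nonincreasing in $\beta$. If $t'$ and $t''$ have
disjoint supports, then
\begin{equation}\label{eq:supermodular}
z(t+t'+t'')\,z(t)\geq z(t+t')\,z(t+t'')\, .
\end{equation}
\end{lemma}

\begin{proof}
Work in finite volume. For admissible $t$, we have
$\partial_\beta\log z(t)=\sum_{xy}[G^t(x,y)-G^0(x,y)]\leq0$. If the right
side of \eqref{eq:supermodular} is positive, then $t+t'+t''$ is admissible.
For $x\neq y$, the derivative $\partial_{r_x}\partial_{r_y}\log Z^t$ is a
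nonnegative combination of expectations and covariances of cosines, so it
is nonnegative. Integrating gives \eqref{eq:supermodular}.
\end{proof}

\subsection{The expansion}\label{ssec:expansion}

A \defn{stem} $a$ of length $\abs a=n\geq0$ is a nearest-neighbor path
$x_0,\dots,x_n$ with holding times $s_0,\dots,s_{n-1}>0$. Its tip is
$a^+=x_n$. A \defn{walk} $\gamma$ of length $n$ is such a stem with one
more holding time $s_n$. Their local times and measures are
\[
t_a=\sum_{i<n}s_i\delta_{x_i},\qquad
t_\gamma=t_a+s_n\delta_{x_n},\qquad
\mathrm da=(\beta/2)^n\prod_{i<n}\mathrm ds_i,\qquad
\mathrm d\gamma=\mathrm da\dd s_n\, .
\]
Integration includes summation over paths. Cutting a stem or a walk on
arrival at $x_i$ splits it into a stem followed by a stem or a walk. Under
this operation the local times add and the measure factorizes.

\begin{lemma}[Brydges--Fr\"ohlich--Spencer]\label{lem:expansion}
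Let $t$ be admissible and let $F$ be a polynomial in the variables
$\phi_w,\overline\phi_w$. For every $\beta>0$ and $n\geq0$, in finite or
infinite volume,
\begin{equation}\label{eq:expansion}
\begin{split}
z(t)\av{\phi_xF}^t={}&\sum_w\int_{\gamma\colon x\to w,\ \abs\gamma<n}
z(t+t_\gamma)\av{\partial F/\partial\overline\phi_w}^{t+t_\gamma}\dd\gamma\\
&+\int_{a\text{ from }x,\ \abs a=n}
z(t+t_a)\av{\phi_{a^+}F}^{t+t_a}\dd a\, .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
If $f$ is an everywhere convergent power series in $\phi$ and
$\overline\phi$, then
\[
\int re^{i\theta}f(re^{i\theta})\dd\theta
=\int_0^{r^2}\!\!\int\frac{\partial f}{\partial\overline\phi}
\bigl(\sqrt{r^2-s}\,e^{i\theta}\bigr)\dd\theta\dd s\, ,
\]
as one checks on monomials. In finite volume, apply this at the site $x$ to
the product of $F$ and the weight
$\exp(\frac\beta2\sum_{uv}(\phi_u\overline\phi_v+\overline\phi_u\phi_v))$.
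This is \eqref{eq:expansion} for $n=1$. Iterate, and pass to infinite
volume by bounded convergence.
\end{proof}

Define
\[
\pi^t_n(x,y)\coloneqq\int_{a\colon x\to y,\ \abs a=n}\frac{z(t+t_a)}{z(t)}\dd a,
\qquad
W^t_n(x,y)\coloneqq\int_{\gamma\colon x\to y,\ \abs\gamma=n}
\frac{z(t+t_\gamma)}{z(t)}\dd\gamma\, ,
\]
and abbreviate $\pi_n=\pi_n^0(0,\cdot)$ and $W_n=W_n^0(0,\cdot)$. A stem of
length $n+1$ is a walk of length $n$ followed by a jump, so
$\pi^t_{n+1}(x,y)=\frac\beta2\sum_{y'\sim y}W_n^t(x,y')$. Taking
$F=\overline\phi_y$ in \eqref{eq:expansion} gives $\sum_nW_n^t\leq G^t$.
Therefore, with
\[
H\coloneqq\delta_0+\tfrac\beta2D*G,\qquad\norm H_1=1+3\beta\chi\, ,
\]
we have
\begin{equation}\label{eq:stems}
\sum_n\pi_n^t(x,y)\leq H(y-x),\qquad
\sum_n(n+1)\pi_n^t(x,y)\leq(H*H)(y-x)\, .
\end{equation}
For the second inequality, cut the stem at each of its $n+1$ positions and
apply the first inequality to the later piece and then to the earlier one.

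In finite volume, and in infinite volume when $\beta<\beta_c$, the sum
$\sum_{n,y}\pi_n^t(x,y)$ is finite. In these cases the last term of
\eqref{eq:expansion} tends to zero as $n\to\infty$, and in particular
$G^t=\sum_nW_n^t$.

\subsection{Diagram bounds}\label{ssec:diagrams}

\begin{lemma}\label{lem:diagrams}
Let $\beta<\beta_c$, and let $t$ and $t+t'$ be admissible, with $t'\geq0$.
Then
\begin{equation}\label{eq:perturb}
0\leq G^t(x,y)-G^{t+t'}(x,y)\leq\sum_{w\in\supp t'}H(w-x)G(y-w)\, ,
\end{equation}
and
\begin{equation}\label{eq:four}
\begin{split}
0&\leq G^t(x,u)G^t(y,v)+G^t(x,v)G^t(y,u)
-\av{\phi_x\phi_y\overline\phi_u\overline\phi_v}^t\\
&\leq2\sum_wH(w-x)H(w-y)G(u-w)G(v-w)\, .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Cutting at a visit to $w$ shows that the walks through $w$ contribute at
most $H(w-x)G(y-w)$ to $G^t(x,y)$. By \eqref{eq:supermodular}, a walk that
avoids $\supp t'$ contributes at least as much to $G^{t+t'}$ as to $G^t$.
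This proves \eqref{eq:perturb}. Next, \eqref{eq:expansion} gives
\[
\av{\phi_x\phi_y\overline\phi_u\overline\phi_v}^t
=\int_{\gamma\colon x\to u}\frac{z(t+t_\gamma)}{z(t)}G^{t+t_\gamma}(y,v)\dd\gamma
+\int_{\gamma\colon x\to v}\frac{z(t+t_\gamma)}{z(t)}G^{t+t_\gamma}(y,u)\dd\gamma\, .
\]
Apply \eqref{eq:perturb} with $t'=t_\gamma$, followed by the bound on the
walks through $w$, to obtain \eqref{eq:four}.
\end{proof}

\begin{lemma}\label{lem:temperatures}
Let $0<\beta'<\beta_c$ and $\beta\geq\beta'$. Then
\begin{gather}
W_{n,\beta}\leq(\beta/\beta')^nW_{n,\beta'},\qquad
\pi_{n,\beta}\leq(\beta/\beta')^n\pi_{n,\beta'},\label{eq:compare}\\
G_\beta\leq\sum_{j\geq0}\Bigl(\frac{\beta-\beta'}2\Bigr)^j
G_{\beta'}*(D*G_{\beta'})^{*j}\, .\label{eq:series}
\end{gather}
Consequently $\chi(\beta')\geq1/[3(\beta_c-\beta')]$ and
$\norm{G_*}_1=\infty$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:z} gives \eqref{eq:compare}, in finite and infinite volume.
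Marking $j$ jumps divides a walk into $j+1$ walks. Integrating these from
last to first gives
\[
\sum_n\binom njW_{n,\beta'}\leq(\beta'/2)^jG_{\beta'}*(D*G_{\beta'})^{*j}\, .
\]
Expand $(\beta/\beta')^n=\sum_j\binom nj(\beta/\beta'-1)^j$ and sum
\eqref{eq:compare} over $n$ in finite volume. Letting
$\Lambda\uparrow\Z^3$ proves \eqref{eq:series}. The $j$th term there has
mass $\chi(\beta')[3(\beta-\beta')\chi(\beta')]^j$. If
$3(\beta_c-\beta')\chi(\beta')$ were less than $1$, then $\chi$ would be
finite slightly above $\beta_c$, contrary to the definition of $\beta_c$.
\end{proof}

\section{The variational bound}\label{sec:variational}

We now prove \eqref{eq:overview-bound} by expanding a square in the space
of Lemma~\ref{lem:gram}.

\begin{lemma}\label{lem:variational}
Let $\beta<\beta_c$, let $t$ be admissible, and let
$\omega\colon\Z^3\to[0,\infty)$ have finite support. For all $x,y$,
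\begin{equation}\label{eq:var}
G^t(y,x)\geq2\sum_u\omega(u)G^t(y,u)G^t(u,x)
-2\sum_{u,v}\omega(u)\omega(v)G^t(y,u)G^t(u,v)G^t(v,x)\, .
\end{equation}
\end{lemma}

\begin{proof}
In a large finite volume, form the vectors $N(P)$ for the couplings
$\beta r_ur_v$, and set
\[
V\coloneqq N(\delta_y-\delta_x)
-\sum_u\omega(u)r_u^2N(\delta_y+\delta_x-2\delta_u)\, .
\]
Compute $\norm V_2^2$ from \eqref{eq:gram}. The three kinds of terms
correspond to the pairs $(A,B)$ equal to
\[
(\delta_y-\delta_x,\,0),\qquad
(\delta_y-\delta_u,\,\delta_u-\delta_x),\qquad
(\delta_y+\delta_x-\delta_u-\delta_v,\,\delta_v-\delta_u)\, .
\]
After multiplication by $r_xr_y/(Z^t)^2$, the result is
\[
0\leq G^t(y,x)-2\sum_u\omega(u)G^t(y,u)G^t(u,x)
+\sum_{u,v}\omega(u)\omega(v)
\av{\phi_y\phi_x\overline\phi_u\overline\phi_v}^t\,G^t(u,v)\, .
\]
Pass to infinite volume and apply the first inequality of \eqref{eq:four}.
The two pairings contribute equally, by symmetry in $u$ and $v$.
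\end{proof}

\begin{remark}
Since $G^t(w,w)\leq1$, the choice $\omega=\frac12\delta_w$ gives
\begin{equation}\label{eq:one-point}
G^t(y,x)\geq\tfrac12G^t(y,w)G^t(w,x)\, .
\end{equation}
This is enough for the next section. In Section~\ref{sec:memory} we cannot
afford to lose a constant factor.
\end{remark}

\section{The susceptibility}\label{sec:susceptibility}

From here until the end of the proof of Theorem~\ref{thm:main}, we assume
\eqref{eq:bubble}. Then $H_*\in\ell^2$ as well. Squaring \eqref{eq:mms} and
summing over $y$ gives
\begin{equation}\label{eq:decay}
G_*(x)+H_*(x)\leq C(1+\abs x)^{-3/2}\, .
\end{equation}

\begin{proposition}\label{prop:chi}
Assume \eqref{eq:bubble}. For $\beta_c/2\leq\beta<\beta_c$,
\begin{equation}\label{eq:chi}
\frac1{3(\beta_c-\beta)}\leq\chi(\beta)\leq\frac C{\beta_c-\beta}\, .
\end{equation}
\end{proposition}

\begin{proof}
The lower bound is in Lemma~\ref{lem:temperatures}. Write
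$\epsilon_{x,y}=\cos(\theta_x-\theta_y)$. For the upper bound we show that
\begin{equation}\label{eq:derivative}
\sum_{x,y}\Cov(\epsilon_{x,y},\epsilon_{0,e_1})\geq c\chi^2\, .
\end{equation}

\medskip
\noindent\emph{Step 1.}
Fix $\ell\geq1$ and set
\[
I=\{ne_1:-\ell<n\leq\ell\},\qquad u=-\ell e_1,\qquad v=(\ell+1)e_1,
\qquad t=\1_I\, .
\]
Delete the edge $\{0,e_1\}$ and every edge that meets $I$ and is not
parallel to $e_1$. The sites of $I$ now form two dangling paths of $\ell$
edges, one from $u$ to $0$ and the other from $v$ to $e_1$. The angle
increments along these paths are independent of each other and of the spins
outside $I$. They are symmetric, and their cosines have a common mean
$\kappa\geq c$. The spins outside $I$ have the law $\av\cdot^t$.

At most $9\ell$ edges were deleted, so the partition function decreased by
a factor of at most $e^{9\beta\ell}$. The last assertion of
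Lemma~\ref{lem:gram} therefore gives, for $x,y\notin I$,
\begin{equation}\label{eq:open}
\Cov(\epsilon_{x,y},\epsilon_{0,e_1})\geq
e^{-18\beta\ell}\kappa^{2\ell}\Cov^t(\epsilon_{x,y},\epsilon_{u,v})\, .
\end{equation}
Let $\chi^t(w)=\sum_xG^t(w,x)$. For $x,y\notin I$, the expectation
$\av{\epsilon_{x,y}\epsilon_{u,v}}^t$ is the average of
$\av{\phi_x\phi_u\overline\phi_y\overline\phi_v}^t$ and
$\av{\phi_x\phi_v\overline\phi_y\overline\phi_u}^t$. Since $G^t$ vanishes
when an argument lies in $I$, the second inequality of \eqref{eq:four} gives
\begin{equation}\label{eq:open-bubble}
\sum_{x,y\notin I}\Cov^t(\epsilon_{x,y},\epsilon_{u,v})
\geq\chi^t(u)\chi^t(v)-2\chi\norm H_1(H_**G_*)(u-v)\, .
\end{equation}

\medskip
\noindent\emph{Step 2.}
By \eqref{eq:decay}, there is $n_0$ with $\sum_{n>n_0}H_*(ne_1)\leq1/2$.
For $w=u-n_0e_1$, summing \eqref{eq:perturb} gives $\chi^t(w)\geq\chi/2$.
Keeping only the edges of the segment from $u$ to $w$ shows that
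$G^t(u,w)\geq\kappa^{n_0}$. By \eqref{eq:one-point} and symmetry,
\[
\chi^t(u)=\chi^t(v)\geq\kappa^{n_0}\chi/4\, .
\]
This bound does not depend on $\ell$. The convolution of two $\ell^2$
functions vanishes at infinity, so for a large fixed $\ell$ the right side
of \eqref{eq:open-bubble} is at least $c\chi^2$. All terms in
\eqref{eq:derivative} are nonnegative, and \eqref{eq:open} now proves
\eqref{eq:derivative}.

\medskip
\noindent\emph{Step 3.}
In finite volume, the derivative of $\av{\epsilon_{0,x}}$ in $\beta$ is the
sum of its covariances with the edge energies. Fatou's lemma, translation
invariance, and \eqref{eq:derivative} give
\[
\chi(b)\geq f(b)\coloneqq\chi(\beta)+c\int_\beta^b\chi(b')^2\dd b'
\qquad(\beta\leq b<\beta_c)\, .
\]
Hence $(1/f)'\leq-c$ almost everywhere. Integrating up to $\beta_c$ yields
$1/\chi(\beta)\geq c(\beta_c-\beta)$.
\end{proof}

\section{Loss of memory}\label{sec:memory}

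By \eqref{eq:expansion}, the continuations of a stem $a$ that end at $x$
have total weight $G^{t_a}(a^+,x)$. For admissible $t_a$, we measure how
much they remember of $a$ by
\begin{equation}\label{eq:error}
\Err(a)\coloneqq\inf_{\lambda\in\R}
\norm{G^{t_a}(a^+,\cdot)-\lambda G(\cdot-a^+)}_1\leq\chi\, .
\end{equation}
This quantity is unchanged when $a$ is translated. Stems in the integrals
below start at the origin unless we say otherwise. Their total weight is
$\int z(t_a)\dd a=\norm H_1\leq C\chi$.

\begin{proposition}\label{prop:memory}
Assume \eqref{eq:bubble}. Then
\[
\int z(t_a)\Err(a)\dd a=o(\chi^2)\, .
\]
\end{proposition}

\subsection{The test function}\label{ssec:test}

For an integer $R\geq1$, set
\[
F_R(u)\coloneqq\prod_{i=1}^3\Bigl(1-\frac{\abs{u_i}}R\Bigr)_+,\qquad
\omega_R\coloneqq\frac{F_R}{\sum_uF_R(u)G_*(u)},\qquad
h_R\coloneqq\omega_R*G_*\, .
\]
Up to a positive factor, $h_R(u)$ is the critical covariance of the sums of
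$e^{i\theta_x}$ over a cube of side $R$ and over its translate by $u$.
Cauchy--Schwarz gives
\begin{equation}\label{eq:h}
0\leq h_R\leq h_R(0)=1\, .
\end{equation}
Each $h_R$ vanishes at infinity by \eqref{eq:decay}. Also,
$\norm{\omega_R}_\infty\to0$ as $R\to\infty$, because $\norm{G_*}_1=\infty$.
For admissible $t$, define
\begin{equation}\label{eq:psi}
\psi(t,y)\coloneqq\limsup_{R\to\infty}\sum_u\omega_R(u)G_*^t(y,u)\, .
\end{equation}
The sum is at most $h_R(y)$, so $0\leq\psi\leq1$.

\begin{lemma}\label{lem:lower}
Assume \eqref{eq:bubble}. For fixed admissible $t$ and fixed $y\in\Z^3$,
\[
\bigl\lVert\bigl(\psi(t,y)G-G^t(y,\cdot)\bigr)_+\bigr\rVert_1=o(\chi)\, .
\]
\end{lemma}

\begin{proof}
Write $\psi=\psi(t,y)$, and let $\nu_R$ be the measure on $\Z^3$ with
weights $\omega_R(u)G^t_*(y,u)$. Its mass is at most one, and its weights
tend to zero as $R\to\infty$. Thus $\nu_R(f)\to0$ for every function $f$
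that vanishes at infinity. One such function is
$g(u)\coloneqq\sum_{w\in\supp t}H_*(w-u)$.

Fix $K\geq1$. We can choose $R_1,\dots,R_K$, in this order, so that
\[
\abs{\nu_{R_j}(1)-\psi}\leq\frac1K,\qquad
\nu_{R_j}(g)\leq\frac1K,\qquad
\nu_{R_j}(h_{R_i})\leq\frac1K\quad(i<j)\, .
\]
Let $\omega$, $\nu$, and $h$ be the averages over $j$ of $\omega_{R_j}$,
$\nu_{R_j}$, and $h_{R_j}$. Using \eqref{eq:h} for the pairs with $i\geq j$,
we find
\[
2\nu(h)\leq\frac2{K^2}\sum_{j=1}^K
\Bigl[(K-j+1)\Bigl(\psi+\frac1K\Bigr)+\frac{j-1}K\Bigr]
\leq\psi+\frac3K\, .
\]
Therefore
\begin{equation}\label{eq:gain}
2\nu(1)-2\nu(h)\geq\psi-5/K\, .
\end{equation}

Lemma~\ref{lem:variational} and $G^t(u,v)\leq G(v-u)$ give
$G^t(y,\cdot)\geq\Phi$, where
\[
\Phi(x)\coloneqq2\sum_u\omega(u)G^t(y,u)G^t(u,x)
-2\sum_{u,v}\omega(u)\omega(v)G^t(y,u)G(v-u)G(x-v)\, .
\]
Keep $\omega$ fixed and let $\beta\uparrow\beta_c$. The finitely many
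coefficients $G^t(y,u)$ and $G(v-u)$ increase to their critical values. By
\eqref{eq:shift} and \eqref{eq:perturb}, for fixed $u$ and $v$,
\[
\norm{G(\cdot-v)-G}_1=o(\chi),\qquad
\norm{G^t(u,\cdot)-G}_1\leq g(u)\chi+o(\chi)\, .
\]
It follows that
\[
\bigl\lVert\Phi-[2\nu(1)-2\nu(h)]G\bigr\rVert_1
\leq2\nu(g)\chi+o(\chi)\leq2\chi/K+o(\chi)\, .
\]
With \eqref{eq:gain}, this bounds the norm in the statement by
$7\chi/K+o(\chi)$. Since $K$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The recent past}\label{ssec:recent}

\begin{lemma}\label{lem:recent}
Assume \eqref{eq:bubble}. For every fixed $M\geq1$,
\[
\int_{\abs b=M}z(t_b)\Err(b)\dd b=o(\chi)\, .
\]
\end{lemma}

\begin{proof}
Write $\psi_b=\psi(t_b,b^+)$ and $G^b=G^{t_b}(b^+,\cdot)$. For every
$\beta\leq\beta_c$, equation~\eqref{eq:expansion} reads
\begin{equation}\label{eq:restart}
G=\sum_{j<M}W_j+\int_{\abs b=M}z(t_b)G^b\dd b\, .
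\end{equation}
The stems of length $M$ with admissible local time have measure at most
$(3\beta_c)^M$. At $\beta_c$, sum \eqref{eq:restart} against $\omega_R$ and
let $R\to\infty$. The left side is $1$. The first term on the right tends
to zero, because each $W_j$ has finite support. Fatou's lemma for bounded
functions and Lemma~\ref{lem:z} give
\begin{equation}\label{eq:sum-rule}
1\leq\int_{\abs b=M}z_*(t_b)\psi_b\dd b\Big|_{\beta_c}
\leq(\beta_c/\beta)^M\int_{\abs b=M}z(t_b)\psi_b\dd b\, .
\end{equation}
The factor $(\beta_c/\beta)^M=1+o(1)$ accounts for the dependence of
$\mathrm db$ on $\beta$.

For $\beta<\beta_c$, we have
\[
\norm{G^b-\psi_bG}_1=\norm{G^b}_1-\psi_b\chi+2\norm{(\psi_bG-G^b)_+}_1\, .
\]
Integrate against $z(t_b)\dd b$. The first term gives at most $\chi$, by
\eqref{eq:restart}. The second gives at most $-\chi+o(\chi)$, by
\eqref{eq:sum-rule}. The third gives $o(\chi)$, by Lemma~\ref{lem:lower} and
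dominated convergence. Finally, $\abs{b^+}\leq M$, so \eqref{eq:shift}
lets us replace $G$ by $G(\cdot-b^+)$.
\end{proof}

\subsection{The distant past}\label{ssec:distant}

\begin{proof}[Proof of Proposition~\ref{prop:memory}]
Fix $M$. The stems of length less than $M$ contribute $O(\chi)$. Write any
other stem $a$, with path $x_0,\dots,x_n$, as a stem $a'$ followed by a stem
$b$ of length $M$. Apply \eqref{eq:perturb} with $t=t_b$ and $t'=t_{a'}$ to
get
\begin{equation}\label{eq:split}
\Err(a)\leq\Err(b)+\chi\sum_{i<n-M}H(x_n-x_i)\, .
\end{equation}

To integrate the first term, translate so that $b$ starts at the origin.
Then $a'$ ranges over all stems with tip at the origin, and
\eqref{eq:stems} gives $\int z(t_b+t_{a'})\dd a'\leq z(t_b)\norm H_1$. By
Lemma~\ref{lem:recent}, this term contributes $o(\chi^2)$.

For the second term, cut $a$ on arrival at $x_i$. The later piece has
length greater than $M$. By \eqref{eq:stems} and Cauchy--Schwarz, for every
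admissible $t$ and every $x$,
\[
\sum_y\sum_{l>M}\pi_l^t(x,x+y)H(y)\leq
\varepsilon_M\coloneqq\sum_y\min\bigl\{H_*(y),\norm{H_*}_2^2/M\bigr\}H_*(y)\, .
\]
The earlier piece has total weight $\norm H_1$. Hence the second term of
\eqref{eq:split} contributes at most $C\varepsilon_M\chi^2$. Since
$H_*\in\ell^2$, dominated convergence gives $\varepsilon_M\to0$ as
$M\to\infty$.
\end{proof}

\section{The frequency bound}\label{sec:frequency}

For $\beta<\beta_c$ and even $p\geq2$, define the correlation length of
order $p$ by
\[
\xi_p(\beta)^p\coloneqq\frac1{\chi(\beta)}\sum_xx_1^pG_\beta(x)\, .
\]
It is finite by exponential decay, and it is nondecreasing in $p$. By
\eqref{eq:shift}, we have $\xi_2^2\geq1/2$ when $\beta$ is close to
$\beta_c$.

\begin{proposition}\label{prop:frequency}
Assume \eqref{eq:bubble}. Fix $m\geq1$ and let
$\beta'=\beta_c-m(\beta_c-\beta)$. Uniformly in $k\in\R$,
\begin{equation}\label{eq:frequency}
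\frac1\chi\sum_xG(x)(1-\cos kx_1)\leq Cmk^2\xi_2(\beta')^2+o(1)\, .
\end{equation}
The constant $C$ does not depend on $m$.
\end{proposition}

\begin{proof}
For a stem $a$, put $\lambda_a=\norm{G^{t_a}(a^+,\cdot)}_1/\chi\in[0,1]$.
For every $\lambda$, the norm in \eqref{eq:error} is at least
$\abs{\lambda_a-\lambda}\chi$. Its value at $\lambda=\lambda_a$ is
therefore at most $2\Err(a)$. Set
\[
\rho_n(x)\coloneqq\int_{a\colon0\to x,\ \abs a=n}z(t_a)\lambda_a\dd a
\leq\pi_n(x)\, .
\]
Equation~\eqref{eq:restart} and Proposition~\ref{prop:memory} give the
renewal equation
\begin{equation}\label{eq:renewal}
G=\sum_{j<n}W_j+\rho_n*G+E_n,\qquad
\sum_xE_n(x)=0,\qquad\sum_n\norm{E_n}_1=o(\chi^2)\, .
\end{equation}

Let $w_n=\sum_{j<n}\norm{W_j}_1$. Summing \eqref{eq:renewal} over $\Z^3$
gives, for $n\geq1$,
\[
1-w_n/\chi=\norm{\rho_n}_1\leq\norm{\pi_n}_1=3\beta(w_n-w_{n-1})\, .
\]
Thus $w_n-w_{n-1}\geq1/(6\beta)$ as long as $w_n\leq\chi/2$, and
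\begin{equation}\label{eq:w}
w_n\geq\min\{\chi/2,\ n/(6\beta)\}\, .
\end{equation}
Write $[f]=\sum_xf(x)(1-\cos kx_1)$. Since $G$ is even,
\[
[\rho_n*G]=\norm{\rho_n}_1[G]+[\rho_n](\chi-[G])
\leq\norm{\rho_n}_1[G]+\chi[\pi_n]\, .
\]
Applying $[\,\cdot\,]$ to \eqref{eq:renewal}, we obtain
\begin{equation}\label{eq:one-n}
\frac{w_n}\chi[G]\leq\sum_{j<n}[W_j]+\chi[\pi_n]+2\norm{E_n}_1\, .
\end{equation}

Take $s=\lceil1/(\beta_c-\beta')\rceil$. For $\beta$ close enough to
$\beta_c$, Proposition~\ref{prop:chi} gives
\[
\chi(\beta')\leq Cs,\qquad c\chi/m\leq s\leq C\chi\, .
\]
Also $(\beta/\beta')^{2s}\leq C$, so \eqref{eq:compare} gives
\[
\sum_{j<2s}\bigl([W_j]+[\pi_j]\bigr)\leq C\bigl([G_{\beta'}]+[H_{\beta'}]\bigr)
\leq Csk^2\xi_2(\beta')^2\, .
\]
Sum \eqref{eq:one-n} over $s\leq n<2s$. For these $n$ we have $w_n\geq cs$
by \eqref{eq:w}. Hence
\[
cs^2[G]/\chi\leq C\chi sk^2\xi_2(\beta')^2+o(\chi^2)\, ,
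\]
and division by $s^2$ proves \eqref{eq:frequency}.
\end{proof}

The left side of \eqref{eq:frequency} detects typical displacements, whereas
$\xi_2$ could be dominated by rare ones. The next lemma shows that a high
moment can grow quickly only when it is comparable to the second moment.
What matters is that the constant $4$ does not depend on $p$.

\begin{lemma}\label{lem:moments}
Let $p\geq4$ be even. If $\beta'<\beta<\beta_c$,
$\xi_2(\beta')^2\geq1/2$, and $3(\beta-\beta')\chi(\beta')\leq1/2$, then
\[
\xi_p(\beta)^p\leq4\xi_p(\beta')^p+C_p\,\xi_2(\beta')^2\xi_p(\beta')^{p-2}\, ,
\]
where $C_p$ depends only on $p$.
\end{lemma}

\begin{proof}
Let $X$ and $Y$ be the first coordinates of points sampled from
$G_{\beta'}/\chi(\beta')$ and $D/6$. Let $S_j$ be the sum of $j+1$ copies of
$X$ and $j$ copies of $Y$, all independent. By \eqref{eq:series} and
$\chi(\beta)\geq\chi(\beta')$,
\[
\xi_p(\beta)^p\leq\sum_{j\geq0}2^{-j}\,\E S_j^p\, .
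\]
Put $\mu_l=\E\abs X^l$ and expand $\E S_j^p$ into $(2j+1)^p$ terms. Terms
with an odd exponent vanish by symmetry. There are $j+1$ terms $\E X^p$.
Every remaining term is at most $2^{p/2}\mu_2\mu_{p-2}$. Indeed,
$\E Y^l\leq1\leq2^{l/2}\mu_l$ for even $l\geq2$, and by log-convexity a
product of two or more positive even moments of $X$ with total degree $p$
is at most $\mu_2\mu_{p-2}$. The lemma follows from
$\sum_j(j+1)2^{-j}=4$ and $\mu_{p-2}\leq\xi_p(\beta')^{p-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume \eqref{eq:bubble}. By Proposition~\ref{prop:chi}, we can fix
$q\in(0,1)$ so close to $1$ that, for some $j_0$, the sequence
$\beta_j=\beta_c-q^j$ satisfies
\[
3(\beta_{j+1}-\beta_j)\chi(\beta_j)\leq1/2,\qquad
\xi_2(\beta_j)^2\geq1/2\qquad(j\geq j_0)\, .
\]
Fix an even $p\geq4$ with $q^{-3p/5}\geq5$, and write $L_j=\xi_p(\beta_j)$.

By Markov's inequality, at least half of the mass of $G_{\beta_j}$ lies in
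$\{\abs x\leq2L_j\}$. Cauchy--Schwarz gives
\[
\chi(\beta_j)/2\leq(4L_j+1)^{3/2}\norm{G_*}_2\, ,
\]
so $L_j\geq cq^{-2j/3}$ by \eqref{eq:chi}. Since $3/5<2/3$, the sequence
$q^{3j/5}L_j$ tends to infinity. There are therefore infinitely many $j$
such that
\begin{equation}\label{eq:record}
q^{3i/5}L_i\leq q^{3(j+1)/5}L_{j+1}\qquad(j_0\leq i\leq j)\, .
\end{equation}
For such $j$, the case $i=j$ and Lemma~\ref{lem:moments} give
\[
5L_j^p\leq L_{j+1}^p\leq4L_j^p+C\xi_2(\beta_j)^2L_j^{p-2}\, .
\]
Hence $\xi_2(\beta_j)\geq c_0L_j$ for a constant $c_0\in(0,1]$, and
$L_{j+1}\leq CL_j$. Using \eqref{eq:record} again, we get
\begin{equation}\label{eq:earlier}
\xi_2(\beta_{j-l})\leq L_{j-l}\leq Cq^{3l/5}L_j\qquad(0\leq l\leq j-j_0)\, .
\end{equation}

Take $\beta=\beta_j$ and $k=c_0/L_j$. Since
$1-\cos u\geq u^2/2-u^4/24$ and $\xi_4(\beta_j)\leq L_j$, the left side of
\eqref{eq:frequency} is at least $c_0^4/3$. Fix $l$ and take $m=q^{-l}$, so
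that $\beta'=\beta_{j-l}$. Let $j\to\infty$ along the indices satisfying
\eqref{eq:record}. Proposition~\ref{prop:frequency} and \eqref{eq:earlier}
give
\[
c_0^4/3\leq Cq^{-l}q^{6l/5}=Cq^{l/5}\, ,
\]
with $C$ independent of $l$. This is false for large $l$, so
\eqref{eq:bubble} cannot hold.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eta}]
By \eqref{eq:mms}, $G_*(x)\leq G_*(\abs xe_1)$. Theorem~\ref{thm:main}
therefore gives $\sum_nn^2G_*(ne_1)^2=\infty$, while
$\sum_{n\geq2}n^{-1}(\log n)^{-1-2\varepsilon}$ converges.
\end{proof}

\section{Open questions}\label{sec:open}

\begin{problem}[A bound at every scale]
Is $\sum_{\abs x\leq n}G_{\beta_c}(x)\geq cn^{3/2}$ for all $n$?
Theorem~\ref{thm:main} gives information only along an unspecified
sequence of scales.
\end{problem}

\begin{problem}[Dimension four]
Can the argument be extended to $\Z^4$? There a finite bubble forces only
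that $\xi_2^2/\chi$ be unbounded. To reach a contradiction, one would need
a sufficiently fast rate of convergence in Proposition~\ref{prop:memory}.
\end{problem}

\begin{problem}[More components]
Is the critical bubble infinite for the classical Heisenberg model on
$\Z^3$? The walk expansion exists for any number of components, but
Lemma~\ref{lem:gram} uses the group structure of the circle.
\end{problem}

\end{document}
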